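\documentclass[11pt,fleqn,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\range}{range}

\title{Recovering the Kronecker structure of a matrix pencil\\ from inexact data}
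\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perturbation and projection methods compute the eigenvalues of a singular pencil, but not its Kronecker form. The staircase algorithm aims at the full form, but it may amplify data errors exponentially in the size of the pencil. It is shown here that the complete Kronecker structure of an arbitrary $m\times n$ pencil can be recovered in polynomial time from data with error $\eps\le(N\kappa)^{-C}$. Here $N=m+n$, $C$ is an absolute constant, and $\kappa$ is a condition number of the canonical form under structured perturbations. All minimal indices and Jordan block sizes are found exactly, and the eigenvalues are found with an error linear in $\eps$, however large the blocks are. The method needs two rank decisions. As a special case, the Jordan form of a matrix is recovered from a number of correct digits that is logarithmic in its size and its condition number.
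\end{abstract}

\noindent\textbf{Key words.} Singular pencil, Kronecker canonical form, Jordan canonical form, minimal indices, staircase algorithm, condition number, endomorphism algebra.

\smallskip
\noindent\textbf{AMS subject classifications.} 65F15, 15A21, 15A22, 65F22, 16G20.

\section{Introduction}\label{sec:intro}
Our subject is the generalized eigenvalue problem
\begin{equation}\label{gep}
Ax=\lambda\,Bx,\qquad A,B\in\C^{m,n},
\end{equation}
where the pencil $P=A-\lambda B$ may be singular and is known only up to an error of norm $\eps$. A complete solution of \eqref{gep} consists of the eigenvalues, the sizes of the Jordan blocks, and the minimal indices of $P$. The discrete part of this information matters in applications. It contains the controllability indices of a linear system and the index of a differential-algebraic equation, and for $B=I$ it is the Jordan structure of $A$. Since an arbitrarily small perturbation can destroy this structure, the task is to infer the structure of $P$ from a nearby pencil that in general does not have it.

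The standard tool is the staircase algorithm; see \cite{GW,KR} for matrices, \cite{VD} for pencils, and \cite{DK} for the software Guptri. It is backward stable, but it makes up to order $m+n$ rank decisions, each of which depends on the previous ones. Errors can grow geometrically along this chain. The resulting failures are well documented \cite{Paige,DE} and were explained geometrically by Edelman and Ma \cite{EM}. Following Kahan's idea \cite{Kahan} that a problem may be well conditioned once its structure is fixed, Zeng and Li \cite{ZL} gave a well-posed formulation of the numerical Jordan form, together with a two-stage algorithm whose refinement stage converges locally when the structure has been identified. For exact integer input the Jordan form is computable in polynomial time (see \cite{DKRS}), but such algorithms do not tolerate errors in the data.

The unreliability of the staircase has motivated methods that avoid it. Hochstenbach, Mehl, and Plestenjak use rank-completing perturbations, projections, and augmentation \cite{HMP1,HMP2}, and they extend these techniques to Hermitian pencils in \cite{HMP3}, which is the starting point of this work; see also \cite{LN,KP}. These methods deliver eigenvalues but not the Kronecker form. This gap is pointed out by Blazhko and Wojtylak \cite{BW}, who give a method that detects index two in regular pencils. To the best of our knowledge, no efficient method has been proved to find the Kronecker structure, or even the Jordan structure of a nilpotent matrix, when the data error is inverse polynomial in the size and the condition number.

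We give such a method. Put $N=m+n$, and let $\kappa$ measure the first order sensitivity of the transformation matrices and of the eigenvalues when the sizes of the blocks are kept fixed (Definition~\ref{def:kappa}). Our main result, Theorem~\ref{thm:main}, reads as follows.
\begin{quote}
\emph{If $\eps\le(N\kappa)^{-C}$, then $O(N^6)$ operations suffice to determine the Kronecker structure of $P$ exactly and its eigenvalues with error at most $(N\kappa)^c\,\eps$. The constants $c$ and $C$ are absolute.}
\end{quote}
In particular, the exponents do not depend on the sizes of the blocks. Every Kronecker structure contains pencils for which $\kappa$ is polynomial in $N$, and on some of these the staircase algorithm needs order $N$ correct digits, whereas order $\log N$ digits suffice here.

The method works with the algebra $\cC$ of endomorphisms of $P$. Several ingredients are known. The singular values of the linear map that defines $\cC$ were used by Edelman, Elmroth, and K{\aa}gstr\"om \cite{EEK} to bound the distance to less generic orbits. Maehara and Murota \cite{MM} use an approximate commutant to block diagonalize $*$-algebras, which are semisimple. In exact arithmetic, an algebra is decomposed by removing the radical with Dickson's trace form and splitting the center with a random element \cite{FR,Eberly}. This last approach is unstable in our setting, because the trace form can have exponentially small positive singular values (Example~\ref{ex:trace}). The new points are a polynomial bound for the conditioning of the characters of $\cC$, and the observation that another classical bilinear form, the Cartan form, reveals their span with a polynomial gap.

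We proceed as follows. Section~\ref{sec:prelim} collects known facts and defines $\kappa$. Sections~\ref{sec:char} and~\ref{sec:cartan} treat the characters and the Cartan form. The algorithm and the main theorem follow in Section~\ref{sec:alg}. In Section~\ref{sec:cond} we bound $\kappa$ by classical quantities and give two examples, and Section~\ref{sec:concl} contains conclusions.

\section{Preliminaries}\label{sec:prelim}
We identify $P$ with the pair $(A,B)$. Matrices and pairs carry the Frobenius norm, and linear maps and functionals on them carry the induced norm. Throughout, $\|P\|\le1$ and $N=m+n\ge2$.

\begin{theorem}[Kronecker canonical form \cite{Gan}]
Every pencil is strictly equivalent to a direct sum, unique up to order, of blocks $L_d=[\,0\ \,I_d\,]-\lambda[\,I_d\ \,0\,]$ and $L_d^\top$ with $d\ge0$, and $s\times s$ Jordan blocks $J_s(\mu)$ with eigenvalue $\mu\in\C\cup\{\infty\}$.
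\end{theorem}

Let $K_1,\dots,K_q$ be the distinct blocks of $P$. The block $K_a$ has size $m_a\times n_a$ and occurs $k_a$ times; its copies form \emph{component} $a$. With $N_a=m_a+n_a$ we have $\sum_aN_ak_a=N$. The \emph{Kronecker structure} consists of the types, sizes, and multiplicities of the components, and of the information which Jordan components have the same eigenvalue.

For $|\alpha|^2+|\beta|^2=1$, the \emph{rotation} $(A,B)\mapsto(\beta A-\alpha B,\ \bar\alpha A+\bar\beta B)$ moves the eigenvalue $\alpha/\beta$ to zero. It preserves $\|P\|$, the Kronecker structure, and chordal distances between eigenvalues.

Let $\cG=\C^{n,n}\times\C^{m,m}$, an algebra under componentwise multiplication. For $X=(X_1,X_2)\in\cG$ and $E\in\C^{m,n}$ we write
\[
[E,X]=EX_1-X_2E,\qquad \tr X=\tr X_1+\tr X_2,\qquad \str X=\tr X_1-\tr X_2 .
\]
The range of the map
\[
\cT X=([A,X],\,[B,X])
\]
is the tangent space to the orbit of $P$ under strict equivalence. Its kernel $\cC$ is the \emph{endomorphism algebra} of $P$. We denote by $\Pi$ and $Q$ the orthogonal projectors onto $\cC$ and $(\range\cT)^\perp$, and we set $\nu=\max\{1,\|\cT^+\|\}$, where $\cT^+$ is the pseudoinverse. Neither $\cC$ nor $\nu$ is changed by a rotation.

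We recall some standard facts \cite{ASS,Ringel}. A homomorphism from $(A,B)$ to $(A',B')$ is a pair with $A'X_1=X_2A$ and $B'X_1=X_2B$. In canonical coordinates, $X\in\cC$ is a block matrix of homomorphisms between Kronecker blocks, and every endomorphism of a single block is a scalar plus a nilpotent. The scalars that belong to component $a$ form a matrix $\rho_a(X)\in\C^{k_a,k_a}$. The maps $\rho_1,\dots,\rho_q$ are the irreducible representations of $\cC$, and their common kernel is the radical. Their \emph{characters} $\chi_a=\tr\rho_a$ satisfy
\begin{equation}\label{eq:traces}
\tr X=\sum_aN_a\,\chi_a(X),\qquad \str X=\sum_a(n_a-m_a)\,\chi_a(X),\qquad X\in\cC .
\end{equation}
An element that equals $\bigoplus_ac_a\otimes I$ in canonical coordinates, with $c_a\in\C^{k_a,k_a}$, is called a \emph{Levi element}. It lies in $\cC$ and is mapped to $c_a$ by $\rho_a$. The projector $e_a$ onto component $a$ is an example. Levi elements will serve as algebraic tools only, and no bound on their norms is assumed.

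If $e_a$ does not vanish on a finite-dimensional left $\cC$-module $\mathcal K$, then $\rho_a$ is a composition factor of $\mathcal K$. Hence, for $X\in\cC$,
\begin{equation}\label{eq:module}
|\chi_a(X)|\le k_a\cdot(\text{spectral radius of $X$ on $\mathcal K$}).
\end{equation}
Finally, the dimension $h(K,K')$ of the space of homomorphisms from $K$ to $K'$ is given by \cite{DE,Ringel}
\begin{equation}\label{eq:hom}
\begin{aligned}
&h(L_d,L_{d'})=h(L_{d'}^\top,L_d^\top)=(d-d'+1)_+, && h(L_d^\top,L_{d'})=d+d',\\
&h(J_s(\mu),L_d)=h(L_d^\top,J_s(\mu))=s, && h(J_s(\mu),J_{s'}(\mu))=\min\{s,s'\},
\end{aligned}
\end{equation}
where $x_+=\max\{x,0\}$. It is zero in all other cases.

A curve $P(t)=S(t)\diag(P_1(t),\dots,P_r(t))\,T(t)$ with $P(0)=P$ is \emph{block-preserving} if all factors are smooth, $S(t)$ and $T(t)$ are nonsingular, and each $P_j(t)$ is strictly equivalent to a single Kronecker block. For a Jordan component $a$, let $\mu_a(t)$ be the mean of the eigenvalues of those $P_j(t)$ for which $P_j(0)$ is equivalent to $K_a$. At the eigenvalue $\infty$ we use reciprocals.

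\begin{definition}\label{def:kappa}
The \emph{condition number} $\kappa=\kappa(P)$ is the least number $\kappa\ge1$ such that
\begin{enumerate}
\item $\|\cT^+\|\le\kappa$;
\item $|\mu_a'(0)|\le\kappa\,(1+|\mu_a(0)|^2)\,\|P'(0)\|$ for every block-preserving curve and every Jordan component $a$;
\item distinct eigenvalues of $P$ have chordal distance at least $1/\kappa$.
\end{enumerate}
\end{definition}

Thus 1) bounds the change of the transformation matrices under perturbations within the orbit, and 2) bounds the chordal speed of the eigenvalues under perturbations that keep the block sizes. The number $\kappa$ is invariant under rotations, and it is finite by Proposition~\ref{prop:classical}. We write $x\lesssim y$ if $x\le(N\kappa)^cy$ for an absolute constant $c$.

\section{Conditioning of the characters}\label{sec:char}
We first represent functionals on $\cC$ by elements of $\cG$. Let $J=(I_n,-I_m)$, and put $F\circ E=(FE,EF)\in\cG$ for $F\in\C^{n,m}$ and $E\in\C^{m,n}$. Then
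\begin{equation}\label{eq:adj}
\tr\big(F\,[E,X]\big)=\str\big((F\circ E)X\big).
\end{equation}
For $z\in\C^2$ we write $z\otimes E=(z_1E,z_2E)$.

\begin{lemma}\label{lem:rep}
Let $\xi$ be a linear functional on $\cC$ that vanishes on the radical. Then $\xi(X)=\tr(ZX)$ for a Levi element $Z$, and $\xi(e_a)=N_a\chi_a(Z)$. Let $W\in\cG$ be the element of least norm with $\str(WX)=\xi(X)$ on $\cC$. Then $\|W\|=\|\xi\|$,
\begin{equation}\label{eq:W}
W=JZ+F\circ A+G\circ B\quad\text{for some }F,G\in\C^{n,m},
\end{equation}
and for all $z\in\C^2$ and all linear combinations $M$ of $A$ and $B$ we have
\begin{equation}\label{eq:QW}
Q\,(z\otimes[M,W])=2\,Q\,(z\otimes MZ_1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\xi(X)=\sum_a\tr(c_a\rho_a(X))$ for some matrices $c_a$, and by \eqref{eq:traces} we may take $Z=\bigoplus_a(c_a/N_a)\otimes I$. The form $\str(WX)$ identifies $\cG$ isometrically with its dual, so $\|W\|=\|\xi\|$. Since $W-JZ$ annihilates $\ker\cT$, it lies in the range of the transpose of $\cT$, and \eqref{eq:adj} gives \eqref{eq:W}. Next, $[M,JZ]=2MZ_1$, while $[M,F\circ A+G\circ B]$ has the form $D=ARB-BRA$ with $R$ a linear combination of $F$ and $G$. Now \eqref{eq:QW} follows from $(D,0)=\cT(R\circ B)$ and $(0,D)=-\cT(R\circ A)$.
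\end{proof}

The next result is the key step. Every Kronecker block is a chain with two ends, and we compare the actions of $W$ at these ends. No induction along the chain is needed, which is why no exponential factor appears.

\begin{proposition}\label{prop:key}
Let $\xi(X)=\sum_a\tr(c_a\rho_a(X))$ for $X\in\cC$, and assume that all Jordan components with $c_a\ne0$ belong to the same eigenvalue. Then
\[
|\xi(e_a)|\le5N\nu\,\|\xi\|,\qquad a=1,\dots,q .
\]
\end{proposition}

\begin{proof}
After a rotation, the eigenvalue in question is zero. Let $Z$, $W$, $F$, $G$ be as in Lemma~\ref{lem:rep}. Each block with $c_a\ne0$ has bases $v_i$ of $\C^{n_a}$ and $w_i$ of $\C^{m_a}$ such that
\[
Bv_i=w_i,\qquad Av_i=w_{i-1}.
\]
The index ranges are listed below, and vectors $w_i$ outside the range are zero. The table also lists the two ends of each block, and numbers $\theta$ that are explained further on.
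\begin{center}
\begin{tabular}{l|ll|ll}
\hline
block & range of $v_i$ & range of $w_i$ & first end & second end\\
\hline
$L_d$ & $0,\dots,d$ & $0,\dots,d-1$ & $v_0$, $\ker A$, $\theta=-1$ & $v_d$, $\ker B$, $\theta=2d$\\
$J_s(0)$ & $0,\dots,s-1$ & $0,\dots,s-1$ & $v_0$, $\ker A$, $\theta=-1$ & $w_{s-1}$, $\coker A$, $\theta=2s-1$\\
$L_d^\top$ & $1,\dots,d$ & $0,\dots,d$ & $w_0$, $\coker B$, $\theta=0$ & $w_d$, $\coker A$, $\theta=2d+1$\\
\hline
\end{tabular}
\end{center}
Define $H\in\cG$ by $Hv_i=2i\,v_i$ and $Hw_i=2i\,w_i$ on these blocks, and by zero on the others. On these blocks $[A,H]=2A=[A,J]$ and $[B,H]=0$. Consequently,
\[
W_A'=(J-H)Z+F\circ A\qquad\text{and}\qquad W_B'=HZ+G\circ B
\]
satisfy $W_A'+W_B'=W$ and $[A,W_A']=[B,W_B']=0$. In particular, $\cT W_B'=([A,W],0)$, which has norm at most $\sqrt2\,\|\xi\|$. Hence there is $Y\in\cC$ such that $W_B=W_B'+Y$ has norm at most $\sqrt2\,\nu\|\xi\|$. Put $W_A=W-W_B=W_A'-Y$. Then
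\[
[A,W_A]=[B,W_B]=0,\qquad \|W_A\|,\ \|W_B\|\le(1+\sqrt2)\,\nu\,\|\xi\| .
\]

The element $W_A$ acts on the $\cC$-modules $\ker A$ and $\coker A=\C^m/\range A$, and $F\circ A$ acts as zero on both. So $-W_A$ acts on them as $Y+(H-J)Z$. In the same way, $W_B$ acts on $\ker B$ and $\coker B$ as $Y+HZ$. A block with $c_a\ne0$ meets each of these four modules in at most one dimension, spanned by one of its ends. On that end, $H-J$ (for $A$) or $H$ (for $B$) acts as the scalar $\theta$ in the table. Therefore, on each of the four modules, $-W_A$ or $W_B$ acts as an element $Y+\sum_b\theta_be_bZ$ of $\cC$.

Now fix $a$ with $c_a\ne0$. By \eqref{eq:module},
\[
|\chi_a(Y)+\theta\,\chi_a(Z)|\le k_a(1+\sqrt2)\,\nu\,\|\xi\|
\]
holds for both values of $\theta$ in the row of $K_a$. In every row these two values differ by $N_a$. Subtraction eliminates $\chi_a(Y)$ and yields $|\xi(e_a)|=N_a|\chi_a(Z)|\le5k_a\nu\|\xi\|$.
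\end{proof}

\begin{lemma}\label{lem:shift}
If component $a$ is a Jordan component with eigenvalue zero and $Z$ is a Levi element, then $|\chi_a(Z)|\le k_a\kappa\,\|Q\,(BZ_1,0)\|$.
\end{lemma}

\begin{proof}
By continuity we may assume that all $\rho_b(Z)$ are diagonalizable. In suitable canonical coordinates $Z$ is then a scalar on each block. So, for every $X\in\cG$, the curve $(I-tX_2)(A+tBZ_1-\lambda B)(I+tX_1)$ is block-preserving. It has $\mu_a'(0)=\chi_a(Z)/k_a$ and the tangent vector $(BZ_1,0)+\cT X$. We apply Definition~\ref{def:kappa} and minimize over $X$.
\end{proof}

\begin{theorem}\label{thm:lift}
For every component $a$ there is $Z_a\in\cC$ with
\[
\rho_a(Z_a)=I,\qquad \rho_b(Z_a)=0\ \ (b\ne a),\qquad \|Z_a\|\le10N^2\kappa^2 .
\]
\end{theorem}

\begin{proof}
The least norm of an element with the first two properties is the distance from $e_a$ to the radical. By duality, it is the maximum of $|\xi(e_a)|$ over all functionals $\xi$ of norm one that vanish on the radical. Let $\xi$ be such a functional.

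If $a$ is a Jordan component, we rotate its eigenvalue to zero. By Lemma~\ref{lem:shift} and \eqref{eq:QW},
\[
|\xi(e_a)|=N_a|\chi_a(Z)|\le\tfrac12N_ak_a\kappa\,\|[B,W]\|\le N_ak_a\kappa .
\]
Hence we can choose $Z_a$ with $\|Z_a\|\le N_ak_a\kappa$.

If $a$ is a singular component, let $Y$ be the sum of the elements $Z_b$ just found, so that $\|Y\|\le N\kappa$. The functional $\xi'(X)=\xi(X-YX)$ involves singular components only. It satisfies $\xi'(e_a)=\xi(e_a)$ and $\|\xi'\|\le2N\kappa$. Proposition~\ref{prop:key} gives $|\xi(e_a)|\le10N^2\kappa^2$.
\end{proof}

The elements $Z_a$ need not be idempotent. From now on we extend every functional on $\cC$ to $\cG$ by composing it with $\Pi$, and we set
\[
\varphi_a=N_a\chi_a,\qquad \cU=\operatorname{span}\{\varphi_1,\dots,\varphi_q\}.
\]
By \eqref{eq:module} we have $\|\varphi_a\|\le N$, and $\varphi_b(Z_a)=N_ak_a\delta_{ab}$. Thus Theorem~\ref{thm:lift} shows that \emph{the basis $\varphi_1,\dots,\varphi_q$ of $\cU$ has condition number $\lesssim1$.} Each $\varphi_a$ also determines the eigenvalue of its component.

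\begin{lemma}\label{lem:eig}
Let $a$ be a Jordan component with eigenvalue $\alpha/\beta$, where $|\alpha|^2+|\beta|^2=1$. Define $W\in\cG$ by $\str(WX)=\varphi_a(X)$ for all $X\in\cG$, and put
\[
\Phi(M)=\big(Q\,([M,W],0),\ Q\,(0,[M,W])\big).
\]
Then $\Phi(A)=\alpha w$ and $\Phi(B)=\beta w$ for a vector $w$ with $\|w\|\ge2/\kappa$.
\end{lemma}

\begin{proof}
The map $\Phi$ is linear, and $\|\Phi(M)\|$ is the Frobenius norm of $z\mapsto Q(z\otimes[M,W])$, which is not changed by a rotation. It therefore suffices to show that $\Phi(A)=0$ and $\|\Phi(B)\|\ge2/\kappa$ if the eigenvalue is zero. We use \eqref{eq:QW} with $Z=e_a$. Write $K_a=D-\lambda I$ with $D$ nilpotent, and let $H$ be as in the proof of Proposition~\ref{prop:key}. On this block,
\[
(D,0)=\tfrac12\cT H,\qquad (0,D)=\cT\big((D,0)-\tfrac12H\cdot(D,D)\big).
\]
Hence $\Phi(A)=0$. The bound for $\Phi(B)$ is Lemma~\ref{lem:shift} with $\chi_a(e_a)=k_a$.
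\end{proof}

\section{The Cartan form}\label{sec:cartan}
We now show how $\cU$ and its basis can be obtained from $\Pi$. For $X,Y\in\cG$ we define the \emph{trace form} and the \emph{Cartan form} by
\begin{equation}\label{eq:forms}
\Theta(X,Y)=\tr(\Pi X\cdot\Pi Y),\qquad
\Gamma(X,Y)=\text{trace of the map }Z\mapsto\Pi X\cdot\Pi Z\cdot\Pi Y\text{ on }\cG .
\end{equation}
With $h_{ab}=h(K_a,K_b)$ we have the classical identity
\begin{equation}\label{eq:cartan}
\Gamma(X,Y)=\sum_{a,b}h_{ab}\,\chi_b(X)\,\chi_a(Y).
\end{equation}
To see this, let $X,Y\in\cC$ and split $\cC$ into the spaces of homomorphisms from block $j$ to block $i$. The corresponding diagonal block of $Z\mapsto XZY$ is $Z_{ij}\mapsto X_{ii}Z_{ij}Y_{jj}$, and its only eigenvalue is the product of the scalar parts of $X_{ii}$ and $Y_{jj}$.

The inverse of the matrix $h=[h_{ab}]$ can be exponentially large in $q$. This is remedied by using $h$ and $h^\top$ together.

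\begin{lemma}\label{lem:h}
If $x\in\C^q$ satisfies $\|hx\|_\infty\le1$ and $\|h^\top x\|_\infty\le1$, then $\|x\|_\infty=O(N^5)$.
\end{lemma}

\begin{proof}
Let the components of type $L_d$ be numbered $1,\dots,r$, with $d_1<\dots<d_r$. We use \eqref{eq:hom} and the identity $(y+1)_+=y+1+(-y-1)_+$. For $b\le r$ they give
\[
(hx)_b=\sum_{a\le r}(d_b-d_a+1)_+\,x_a,\qquad
(h^\top x)_b=\sum_{a\le r}(d_b-d_a-1)_+\,x_a+\ell(d_b),
\]
where $\ell$ is an affine function that depends on $x$ but not on $b$. The first equation yields $|x_1|\le1$ and $|x_2|\le N+1$, which settles the case $r\le2$. Subtracting the two equations, we find that
\[
y_b:=x_b+2\sum_{a<b}x_a\quad\text{satisfies}\quad|y_b-\ell(d_b)|\le2 .
\]
So $\ell$ is $O(N)$ at the distinct integers $d_1$ and $d_2$. Hence $\ell(d_b)$ and $y_b$ are $O(N^2)$ for all $b\le r$. From $y_{b+1}-y_b=x_{b+1}+x_b$ we get $x_b=O(N^3)$. The components of type $L_d^\top$ are treated in the same way, with $h$ and $h^\top$ interchanged.

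Finally, let $s_1<s_2<\cdots$ be the block sizes for one eigenvalue, and index the corresponding entries of $x$ accordingly. By \eqref{eq:hom} and the bounds just proved, the sums $y_b=\sum_a\min\{s_a,s_b\}\,x_a$ are $O(N^5)$. With $s_0=y_0=0$ we have $y_b-y_{b-1}=(s_b-s_{b-1})\sum_{a\ge b}x_a$. So the sums $\sum_{a\ge b}x_a$ are $O(N^5)$, and so are their differences $x_b$.
\end{proof}

\begin{theorem}\label{thm:cartan}
Identify $\Gamma$ with its matrix in the standard basis of $\cG$. Then the row space of $\widehat\Gamma=\left[\begin{smallmatrix}\Gamma\\ \Gamma^\top\end{smallmatrix}\right]$ is $\cU$, and $\|\widehat\Gamma^+\|\lesssim1$.
\end{theorem}

\begin{proof}
Let $R$ be the matrix with the rows $\chi_1,\dots,\chi_q$. By \eqref{eq:cartan},
\[
\widehat\Gamma=\begin{bmatrix}R^\top&0\\0&R^\top\end{bmatrix}\begin{bmatrix}h^\top\\ h\end{bmatrix}R .
\]
The first two factors have full column rank and the last one has full row rank. By Theorem~\ref{thm:lift} and Lemma~\ref{lem:h}, all three have pseudoinverses of norm $\lesssim1$.
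\end{proof}

The basis of $\cU$ will be found by an eigenvalue problem. Note that \eqref{eq:traces} implies $\Theta(Z_a,\cdot)=\varphi_a$. Hence the equation $\Theta(X,\cdot)=u$ has a solution of moderate norm for every unit vector $u\in\cU$. This equation may be very ill conditioned, but the next lemma shows that only its residual matters.

\begin{lemma}\label{lem:mult}
Let $u=\sum_bu_b\varphi_b$ and $X\in\cG$. Then for all $Y\in\cG$ and all $a$,
\[
|\varphi_a(\Pi X\cdot\Pi Y)-u_a\varphi_a(Y)|\le\|Z_a\|\,\|\Theta(X,\cdot)-u\|\,\|Y\| .
\]
\end{lemma}

\begin{proof}
Put $Y'=\Pi Y\cdot Z_a\in\cC$. Then $\varphi_a(\Pi X\cdot\Pi Y)=\tr(Z_a\cdot\Pi X\cdot\Pi Y)=\Theta(X,Y')$ and $u_a\varphi_a(Y)=u(Y')$.
\end{proof}

\section{Recovery of the Kronecker structure}\label{sec:alg}
The input of the algorithm is a pencil $\wt P$ and a number $\eps>0$ with $\|\wt P-P\|\le\eps$. The condition number is not required. A tilde marks quantities that are computed from $\wt P$.

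\begin{algorithm}\label{alg}\leavevmode
\begin{enumerate}
\item Compute the SVD of $\wt\cT$ and treat the singular values below $\sqrt\eps$ as zero. This gives projectors $\wt\Pi$ and $\wt Q$. Form $\wt\Theta$ and $\wt\Gamma$ from $\wt\Pi$ by \eqref{eq:forms}.
\item With the same tolerance, compute the row space $\wt\cU$ of $\left[\begin{smallmatrix}\wt\Gamma\\ \wt\Gamma^\top\end{smallmatrix}\right]$, and let $\Pi'$ be the orthogonal projector onto it.
\item Draw $\wt u$ uniformly from the unit sphere of $\wt\cU$, and let $X\in\cG$ minimize
\[
\|\wt\Theta(X,\cdot)-\wt u\|^2+\eps^2\|X\|^2 .
\]
Compute the eigenvalues of the operator $\mathcal D$ on $\wt\cU$ that maps $v$ to the projection under $\Pi'$ of the functional $Y\mapsto v(\wt\Pi X\cdot\wt\Pi Y)$. Repeat this step until these eigenvalues have mutual distances at least $N^{-3}/4$.
\item Write the projection under $\Pi'$ of the functional $Y\mapsto\tr(\wt\Pi Y)$ as a sum $\sum_a\wt\varphi_a$ of eigenvectors of $\mathcal D$, one for each eigenvalue. Compute the elements $\wt Y_a\in\cG$ of least norm with $\wt\varphi_b(\wt Y_a)=\delta_{ab}$.
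\item Round $\str\wt Y_a$ to the nearest of the numbers $0$ and $\pm1/(2d+1)$, $0\le d\le N$. The value $1/(2d+1)$ indicates $L_d$, and $-1/(2d+1)$ indicates $L_d^\top$. The value $0$ indicates a Jordan block; its size $s$ is found by rounding $\wt\Gamma(\wt Y_a,\wt Y_a)$ to the nearest $1/(4s)$, $1\le s\le N$. The multiplicity is the integer nearest to $\wt\varphi_a(I)/N_a$.
\item For each Jordan component, form the two-column matrix $[\,\wt\Phi(\wt A)\ \ \wt\Phi(\wt B)\,]$ of Lemma~\ref{lem:eig} from $\wt\varphi_a$ and $\wt Q$. If $\wt w\,[\,\wt\alpha\ \ \wt\beta\,]$ is a best rank-one approximation, return the eigenvalue $\wt\alpha/\wt\beta$. Declare two eigenvalues equal if their chordal distance is below $\sqrt\eps$.
\end{enumerate}
\end{algorithm}

As usual, we count $O(p^3)$ operations for a singular value or eigenvalue decomposition of order $p$.

\begin{theorem}\label{thm:main}
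There are absolute constants $C>2c>0$ with the following property. Let $P$ be any complex $m\times n$ pencil with $\|P\|\le1$, let $N=m+n\ge2$, and let
\[
\|\wt P-P\|\le\eps\le\big(N\kappa(P)\big)^{-C}.
\]
Then the following statements hold for Algorithm~\ref{alg}.
\begin{enumerate}
\item It returns the exact Kronecker structure of $P$, whichever draw is accepted in Step~3.
\item It returns every eigenvalue of $P$ with chordal error at most $(N\kappa(P))^c\,\eps$.
\item Each draw in Step~3 is accepted with probability at least $1/2$, and the expected cost is $O(N^6)$ operations.
\end{enumerate}
\end{theorem}

\begin{proof}
We write $x\approx y$ if $\|x-y\|\lesssim\eps$. The proof consists of a fixed number of such estimates, and $C$ is chosen large compared with all the exponents in them. We use standard perturbation bounds for singular subspaces, pseudoinverses, and eigenvalue problems \cite{SS}. In particular, suppose that $\|M^+\|\lesssim1$ and $\wt M\approx M$. Then the number of singular values of $\wt M$ that are at least $\sqrt\eps$ is the rank of $M$, and the projectors onto the corresponding singular subspaces of $\wt M$ and $M$ differ by $\lesssim\eps$.

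\emph{Steps 1 and 2.} Since $\|\wt\cT-\cT\|\le\sqrt2\,\eps$ and $\|\cT^+\|\le\kappa$, we get $\wt\Pi\approx\Pi$ and $\wt Q\approx Q$. The forms \eqref{eq:forms} have degree at most three in $\Pi$, so $\wt\Theta\approx\Theta$ and $\wt\Gamma\approx\Gamma$. By Theorem~\ref{thm:cartan}, $\wt\cU$ has dimension $q$, and $\Pi'$ is within $\lesssim\eps$ of the orthogonal projector onto $\cU$. Therefore the vectors $\psi_a=\Pi'\varphi_a\approx\varphi_a$ form a basis of $\wt\cU$ with condition number $\lesssim1$.

\emph{Step 3.} Write $\wt u=\sum_au_a\psi_a$ and put $u=\sum_au_a\varphi_a$. Then $|u_a|\lesssim1$ and $u\approx\wt u$. The element $\sum_au_aZ_a$ has norm $\lesssim1$ and solves $\Theta(X,\cdot)=u$, so the minimum in Step~3 is $\lesssim\eps^2$. Consequently, the minimizer satisfies
\[
\|X\|\lesssim1,\qquad\Theta(X,\cdot)\approx u .
\]
Lemma~\ref{lem:mult} now gives $\mathcal D\psi_a\approx u_a\psi_a$. Thus $\mathcal D\approx\mathcal D_0$, where $\mathcal D_0$ is defined by $\mathcal D_0\psi_a=u_a\psi_a$. By the Bauer--Fike theorem and a continuity argument, the eigenvalues of $\mathcal D$ can be matched with $u_1,\dots,u_q$ up to errors $\lesssim\eps$.

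For $a\ne b$, the functional $\wt u\mapsto u_a-u_b$ takes the value $1$ at $\psi_a$, and $\|\psi_a\|\le N$. So its norm is at least $1/N$. For any nonzero functional $\ell$ on $\wt\cU$, the probability of $|\ell(\wt u)|\le t\|\ell\|$ is at most $qt^2$. Take $t=N^{-2}$ and sum over all pairs. With probability at least $1-q^3/(2N^4)\ge1/2$, all differences $|u_a-u_b|$ are at least $N^{-3}$, and then the draw is accepted. Conversely, for every accepted draw these differences are at least $N^{-3}/8$.

\emph{Step 4.} The operator $\mathcal D_0$ now has a well-conditioned eigenvector basis and separated eigenvalues, so the spectral projectors of $\mathcal D$ and $\mathcal D_0$ differ by $\lesssim\eps$. By \eqref{eq:traces} we have $\tr(\Pi Y)=\sum_a\varphi_a(Y)$. Hence $\wt\varphi_a\approx\varphi_a$ after renumbering. It follows that $\wt Y_a\approx Y_a$, where $Y_a\in\cC$ is the element of least norm with $\varphi_b(Y_a)=\delta_{ab}$, and $\|Y_a\|\lesssim1$.

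\emph{Step 5.} By \eqref{eq:traces} and \eqref{eq:cartan},
\[
\str Y_a=\frac{n_a-m_a}{N_a},\qquad\Gamma(Y_a,Y_a)=\frac{h_{aa}}{N_a^2},\qquad\varphi_a(I)=N_ak_a .
\]
The first number is $1/(2d+1)$ for $L_d$, $-1/(2d+1)$ for $L_d^\top$, and $0$ for a Jordan block. For $J_s(\mu)$ the second number is $1/(4s)$. The admissible values are separated by at least a constant times $N^{-2}$, and the errors are $\lesssim\eps$. So all roundings are correct.

\emph{Step 6.} By Lemma~\ref{lem:eig}, the computed matrix is within $\lesssim\eps$ of $w\,[\,\alpha\ \ \beta\,]$, where $\|w\|\ge2/\kappa$. Hence the chordal error of $\wt\alpha/\wt\beta$ is $\lesssim\eps$. Since distinct eigenvalues are at least $1/\kappa$ apart, equality of eigenvalues is decided correctly.

\emph{Cost.} All matrices have $O(N^2)$ rows and columns. The matrix of the form $(X,Y)\mapsto\operatorname{trace}(Z\mapsto X\cdot\wt\Pi Z\cdot Y)$ consists of entries of $\wt\Pi$ and zeros, and $\wt\Gamma$ is obtained from it by two multiplications with $\wt\Pi$. So every step costs $O(N^6)$ operations.
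\end{proof}

Applying the algorithm to one pencil as an approximation of another gives a separation result.

\begin{corollary}
Let $P$ and $P'$ be $m\times n$ pencils of norm at most one with $\kappa(P),\kappa(P')\le\kappa_0$. If their Kronecker structures differ, then $\|P-P'\|>(N\kappa_0)^{-C}$.
\end{corollary}

\begin{remark}
The proof uses the outcome of each step only up to an error $\lesssim\eps$, and the least squares problem in Step~3 has condition number $\lesssim1/\eps$. With backward stable subroutines, a working precision of $O(\log(N/\eps))$ bits is therefore sufficient.
\end{remark}

\begin{remark}
For Hermitian and real symmetric pencils, the Thompson canonical form \cite{Tho} is determined by the Kronecker form and the sign characteristic. Theorem~\ref{thm:main} recovers everything but the signs, and the data error need not be Hermitian. It also decides which eigenvalues are real, because a nonreal eigenvalue has chordal distance at least $1/\kappa$ from its conjugate. No random eigenvalues are created, so the double random eigenvalues observed for real symmetric perturbations in \cite{HMP3} do not arise.
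\end{remark}

\section{Bounds for the condition number and examples}\label{sec:cond}
We next show that conditions 2) and 3) of Definition~\ref{def:kappa} follow from condition 1) if different eigenvalues can be decoupled by well-conditioned transformations. Nothing is assumed about the transformations that separate the blocks of one eigenvalue, or the singular blocks, from each other. By a rotation we may assume that all eigenvalues are finite.

\begin{proposition}\label{prop:classical}
Let $P=S\diag(P_0,\,M_1-\lambda I,\dots,M_p-\lambda I)\,T$, where $P_0$ has no eigenvalues, $M_i$ has the single eigenvalue $\lambda_i$, and the $\lambda_i$ are distinct. Let $\omega\ge2$ be an upper bound for the norms of $S^{\pm1}$, $T^{\pm1}$, $M_1,\dots,M_p$, and $\cT^+$. Then $\kappa(P)\le(N\omega)^{O(1)}$.
\end{proposition}

\begin{proof}
Let $f_i\in\cC$ be the projector onto the summand $M_i-\lambda I$. Fix $i$, and put
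\[
F=T^{-1}\diag(0,\dots,I,\dots,0)\,S^{-1},\qquad G=-T^{-1}\diag(0,\dots,M_i,\dots,0)\,S^{-1},
\]
with the nonzero blocks in the position of this summand. Then $F\circ B=f_i$ and $F\circ A+G\circ B=0$. For a pair $E=(E_A,E_B)$, define a functional on $\cC$ by
\[
\xi_E(X)=\tr\big(X_1(FE_A+GE_B)\big).
\]
Then $\|\xi_E\|\le(N\omega)^{O(1)}\|E\|$. If $E=\cT Y$, then \eqref{eq:adj} gives $\xi_E(X)=\str(X(F\circ A+G\circ B)Y)=0$.

Let $E=P'(0)$ for a block-preserving curve, and let $\mu_{(j)}(t)$ be the eigenvalue of a square block $P_j(t)$. If we shift this eigenvalue back to $\mu_{(j)}(0)$ in every square block, we obtain a curve in the orbit of $P$. Hence $E-(BZ_1,0)\in\range\cT$, where $Z\in\cC$ acts as $\mu_{(j)}'(0)$ on the square block $j$ and as zero on the singular blocks. It follows that
\[
\xi_E(X)=\tr\big((Xf_iZ)_1\big)=\sum_an_a\tr\big(\rho_a(X)\rho_a(Z)\big),
\]
where the sum is over the components with eigenvalue $\lambda_i$. For these components, $\xi_E(e_a)=n_ak_a\mu_a'(0)$. Proposition~\ref{prop:key} yields $|\mu_a'(0)|\le(N\omega)^{O(1)}\|E\|$, which is condition 2).

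For condition 3), let $i\ne j$, $M_ix=\lambda_ix$, and $y^*M_j=\lambda_jy^*$ with $x,y\ne0$. Place $(xy^*,xy^*)$ in the block position $(i,j)$ and transform it to the coordinates of $P$. The resulting $X\in\cG$ satisfies $\|\cT X\|\le(N\omega)^{O(1)}|\lambda_i-\lambda_j|\,\|X\|$. Since $f_i\,\cC f_j=0$, we have $X=f_i(X-\Pi X)f_j$, and so $\|X\|\le(N\omega)^{O(1)}\|\cT X\|$. Thus $|\lambda_i-\lambda_j|\ge(N\omega)^{-O(1)}$, and the same holds for the chordal distance because $|\lambda_i|\le\omega$.
\end{proof}

\begin{corollary}[Jordan form]\label{cor:jordan}
Let $M\in\C^{n,n}$ with $\|M\|\le1$. Let $\omega\ge2$ bound the norms of the spectral projectors of $M$ and of the pseudoinverse of $X\mapsto MX-XM$. From any matrix within $\eps\le(n\omega)^{-C'}$ of $M$, the Jordan structure of $M$ can be computed exactly, and its eigenvalues with error $(n\omega)^{c'}\eps$, in $O(n^6)$ expected operations. Here $C'>c'$ are absolute constants.
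\end{corollary}

\begin{proof}
For $P=M-\lambda I$, the equation $\cT X=(E_A,E_B)$ is equivalent to $X_2=X_1-E_B$ and $MX_1-X_1M=E_A-E_BM$. Orthonormal bases of the generalized eigenspaces form a matrix $S$ with $\|S^{\pm1}\|\le n\omega$. After scaling $P$ to norm one, we apply Proposition~\ref{prop:classical} and Theorem~\ref{thm:main}.
\end{proof}

If $M$ has a single eigenvalue, the only hypothesis is a gap in the singular values of $X\mapsto MX-XM$. The next result shows that Theorem~\ref{thm:main} has content for every Kronecker structure.

\begin{proposition}\label{prop:every}
Let $\omega\ge2$, and let $K\ne0$ be any Kronecker canonical form whose distinct eigenvalues satisfy $|\lambda_i|\le\omega$ and $|\lambda_i-\lambda_j|\ge1/\omega$, with the off-diagonal ones of the Jordan blocks replaced by $\varrho=(N\omega)^{-3}$. If $S$ and $T$ have condition numbers at most $\omega$, then $P=SKT/\|SKT\|$ satisfies $\kappa(P)\le(N\omega)^{O(1)}$.
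\end{proposition}

\begin{proof}
By Proposition~\ref{prop:classical} it suffices to bound $\|\cT^+\|$. Up to a factor $(N\omega)^{O(1)}$ we may do this for $K$. Then $\cT$ is an orthogonal direct sum of maps
\[
(X_1,X_2)\mapsto(A_bX_1-X_2A_a,\ B_bX_1-X_2B_a),
\]
one for each ordered pair of blocks.

If both blocks are singular, then every entry of the image is a difference of two unknowns, a single unknown up to sign, or zero. Such a map is totally unimodular. So every consistent system has a basic solution whose entries are bounded by the $1$-norm of the right-hand side, and the pseudoinverse has norm $O(N^2)$. For two Jordan blocks with the same eigenvalue $\mu$, the same argument applies after we subtract $\mu$ times the second entry from the first and divide the result by $\varrho$.

In the remaining case, one of the two blocks is a Jordan block with eigenvalue $\mu$, and the other, $K'$, does not have this eigenvalue. The matrix $K'(\mu)$ has full rank and no singular value below $1/(N\omega)$. For $L_d$ and $L_d^\top$ this holds because the squared singular values are $1+|\mu|^2-2|\mu|\cos\frac{j\pi}{d+1}\ge\sin^2\frac{\pi}{d+1}$, $j=1,\dots,d$. If we replace $\varrho$ by zero in the first block, elimination of one unknown reduces the map to multiplication by $K'(\mu)$. So the map then has full rank and no singular value below $1/(3N\omega^2)$. Restoring $\varrho$ changes it by at most $1/(8N\omega^2)$.
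\end{proof}

\begin{example}\label{ex:stair}
The following type of failure of the staircase algorithm is well known; cf.\ \cite{Paige,EM}. Let $D$ be the $d\times d$ lower shift matrix, $d\ge1$, and consider
\[
P_\eta=[\,b\ \ M\,]-\lambda\,[\,0\ \ I\,],\qquad M=\diag(D,2),\qquad b=[\,1\ \ 0\ \cdots\ 0\ \ \eta\,]^\top .
\]
The pencil $P_0$ is a row and column permutation of $L_d\oplus(2-\lambda)$. By Proposition~\ref{prop:every}, its condition number after scaling is $d^{O(1)}$. So Algorithm~\ref{alg} recovers its structure from any perturbation of norm at most $d^{-C''}$, for some constant $C''$ and large $d$.

Started from the kernel of the coefficient of $\lambda$, the staircase algorithm reduces $(M,b)$ to controller Hessenberg form. It tests $\|b\|$ and the subdiagonal entries $\sqrt{g_{j-1}g_{j+1}}/g_j$, $j=1,\dots,d$, where $g_j$ is the Gram determinant of $b,\dots,M^{j-1}b$. We have
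\[
g_j=1+\eta^2(4^j-1)/3\quad(0\le j\le d),\qquad g_{d+1}=\eta^24^d .
\]
For $\eta=2^{-d}$, all $g_j$ lie in $[1,4/3]$. Hence, for every tolerance below $3/4$, the staircase algorithm returns $L_{d+1}$ and misses the eigenvalue. After adding a block $1-2\lambda$, the pencil is by symmetry just as sensitive for the variant that starts from the other coefficient.
\end{example}

\begin{example}\label{ex:trace}
Let $D$ be the $s\times s$ upper shift matrix and $M=\diag(D,D/2)$. On the diagonal blocks, $X\mapsto MX-XM$ is a multiple of a totally unimodular map. On the off-diagonal blocks it is a direct sum of nonsquare bidiagonal Toeplitz matrices with entries of modulus $1$ and $1/2$, whose singular values are at least $1/2$. So, after scaling, Corollary~\ref{cor:jordan} applies with $\omega=s^{O(1)}$.

On the other hand, $M^{s-1}$ has the positive singular values $1$ and $2^{1-s}$. Hence every Jordan basis has condition number at least $2^{s-1}$, and the ranks of the powers of $M$ cannot be decided by thresholding. The trace form fails as well. With $\Delta=\diag(1,2^{-1},\dots,2^{1-s})$, the matrix $X=\left[\begin{smallmatrix}0&\Delta\\0&0\end{smallmatrix}\right]$ commutes with $M$ and is orthogonal to the radical. If $Y$ commutes with $M$, then its $(2,1)$ block is upper triangular with diagonal $y\Delta^{-1}$ for a scalar $y$, and so $|\tr(XY)|=s|y|\le s\,2^{1-s}\|Y\|$. Thus $\Theta$ has an exponentially small positive singular value. This is the reason for using $\Gamma$ in Step~2.
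\end{example}

\section{Conclusions}\label{sec:concl}
We have shown that $O(\log(N\kappa))$ correct digits of a pencil determine its complete Kronecker structure, and that this structure can then be computed in polynomial time. The chain of rank decisions of the staircase algorithm is replaced by two rank decisions, both with a guaranteed gap. The eigenvalues come with an error that is linear in the data error, also for long Jordan blocks and in the presence of singular blocks.

The result has limits. The cost $O(N^6)$ is far above that of the staircase algorithm and of the methods in \cite{HMP1,HMP2,HMP3}. We have not optimized the exponents $c$ and $C$, and we report no numerical experiments. A moderate value of $\kappa$ is sufficient for recovery, but we do not claim that it is necessary. Finally, the algorithm returns the canonical form, but neither the transformation matrices nor a nearby pencil that has this form exactly. Computing such a pencil under the same hypothesis remains open, as does computing the sign characteristic of long Jordan blocks of Hermitian pencils.

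\begin{thebibliography}{99}\small
\bibitem{ASS} I.~Assem, D.~Simson, and A.~Skowro\'nski, \emph{Elements of the Representation Theory of Associative Algebras, Vol.~1}, Cambridge University Press, 2006.
\bibitem{BW} H.~Blazhko and M.~Wojtylak, \emph{A perturbation method for index detection for linear matrix pencils}, arXiv:2603.21771, 2026.
\bibitem{DE} J.~Demmel and A.~Edelman, \emph{The dimension of matrices (matrix pencils) with given Jordan (Kronecker) canonical forms}, Linear Algebra Appl., 230 (1995), pp.~61--87.
\bibitem{DK} J.~Demmel and B.~K{\aa}gstr\"om, \emph{The generalized Schur decomposition of an arbitrary pencil $A-\lambda B$: robust software with error bounds and applications, Parts I and II}, ACM Trans. Math. Software, 19 (1993), pp.~160--201.
\bibitem{DKRS} P.~Dey, R.~Kannan, N.~Ryder, and N.~Srivastava, \emph{Bit complexity of Jordan normal form and spectral factorization}, arXiv:2109.13956, 2021.
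\bibitem{Eberly} W.~Eberly, \emph{Computations for Algebras and Group Representations}, PhD thesis, University of Toronto, 1989.
\bibitem{EEK} A.~Edelman, E.~Elmroth, and B.~K{\aa}gstr\"om, \emph{A geometric approach to perturbation theory of matrices and matrix pencils. Part I: Versal deformations}, SIAM J. Matrix Anal. Appl., 18 (1997), pp.~653--692.
\bibitem{EM} A.~Edelman and Y.~Ma, \emph{Staircase failures explained by orthogonal versal forms}, SIAM J. Matrix Anal. Appl., 21 (2000), pp.~1004--1025.
\bibitem{FR} K.~Friedl and L.~R\'onyai, \emph{Polynomial time solutions of some problems in computational algebra}, in Proc. 17th ACM Symposium on Theory of Computing, 1985, pp.~153--162.
\bibitem{Gan} F.~R.~Gantmacher, \emph{The Theory of Matrices, Vol.~2}, Chelsea, New York, 1959.
\bibitem{GW} G.~H.~Golub and J.~H.~Wilkinson, \emph{Ill-conditioned eigensystems and the computation of the Jordan canonical form}, SIAM Rev., 18 (1976), pp.~578--619.
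\bibitem{HMP1} M.~E.~Hochstenbach, C.~Mehl, and B.~Plestenjak, \emph{Solving singular generalized eigenvalue problems by a rank-completing perturbation}, SIAM J. Matrix Anal. Appl., 40 (2019), pp.~1022--1046.
\bibitem{HMP2} M.~E.~Hochstenbach, C.~Mehl, and B.~Plestenjak, \emph{Solving singular generalized eigenvalue problems. Part II: Projection and augmentation}, SIAM J. Matrix Anal. Appl., 44 (2023), pp.~1589--1618.
\bibitem{HMP3} M.~E.~Hochstenbach, C.~Mehl, and B.~Plestenjak, \emph{Solving singular generalized eigenvalue problems. Part III: Structure preservation}, arXiv preprint, 2024.
\bibitem{KR} B.~K{\aa}gstr\"om and A.~Ruhe, \emph{An algorithm for numerical computation of the Jordan normal form of a complex matrix}, ACM Trans. Math. Software, 6 (1980), pp.~398--419.
\bibitem{Kahan} W.~Kahan, \emph{Conserving confluence curbs ill-condition}, Technical Report 6, Computer Science, University of California, Berkeley, 1972.
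\bibitem{KP} D.~Kressner and B.~Plestenjak, \emph{Analysis of eigenvalue condition numbers for a class of randomized numerical methods for singular matrix pencils}, BIT, 64 (2024).
\bibitem{LN} M.~Lotz and V.~Noferini, \emph{Wilkinson's bus: weak condition numbers, with an application to singular polynomial eigenproblems}, Found. Comput. Math., 20 (2020), pp.~1439--1473.
\bibitem{MM} T.~Maehara and K.~Murota, \emph{Algorithm for error-controlled simultaneous block-diagonalization of matrices}, SIAM J. Matrix Anal. Appl., 32 (2011), pp.~605--620.
\bibitem{Paige} C.~C.~Paige, \emph{Properties of numerical algorithms related to computing controllability}, IEEE Trans. Automat. Control, 26 (1981), pp.~130--138.
\bibitem{Ringel} C.~M.~Ringel, \emph{Tame Algebras and Integral Quadratic Forms}, Lecture Notes in Math. 1099, Springer, 1984.
\bibitem{SS} G.~W.~Stewart and J.-G.~Sun, \emph{Matrix Perturbation Theory}, Academic Press, 1990.
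\bibitem{Tho} R.~C.~Thompson, \emph{The characteristic polynomial of a principal subpencil of a Hermitian matrix pencil}, Linear Algebra Appl., 14 (1976), pp.~135--177.
\bibitem{VD} P.~Van Dooren, \emph{The computation of Kronecker's canonical form of a singular pencil}, Linear Algebra Appl., 27 (1979), pp.~103--140.
\bibitem{ZL} Z.~Zeng and T.-Y.~Li, \emph{A numerical method for computing the Jordan canonical form}, arXiv:2103.02086, 2021.
\end{thebibliography}

\end{document}
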